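# Hypocoercivity, normal diffusion and Fick's law for quantum spin chains with sparse noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study interacting quantum spin chains with a conserved charge and a dephasing noise that may act on an arbitrarily small fraction of the sites. Under a commutator condition of arbitrary order, we prove that the Green–Kubo formula has a finite positive limit, that the density obeys a nonlinear diffusion equation, and that Fick's law holds at any bias. The results cover the XXZ chain with two dephased sites out of every $\ell$, for all $\ell$. Its diffusion constant is of exact order $\ell$ away from half filling. The method combines a hypocoercive estimate for the Wigner–Yanase skew information with a decomposition of the current.

## 1. Introduction

This article concerns the large scale behaviour of the Lindblad equation
$$\partial_t\sigma=L^*\sigma:=-i[H,\sigma]+\sum_{v\in\mathcal V}\gamma_v(v\sigma v^*-\sigma)\tag{1.1}$$
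for a spin chain in which most sites feel no noise. The guiding example is the XXZ chain
$$H=\sum_x h_x,\qquad h_x=S_x^+S_{x+1}^-+S_x^-S_{x+1}^++\Delta(n_x-\tfrac12)(n_{x+1}-\tfrac12),\tag{1.2}$$
dephased at rate $\gamma$ by $\mathcal V=\{Z_x:x\equiv0,1\bmod\ell\}$, where $\ell\ge2$. Between two noisy pairs the dynamics is Hamiltonian and integrable, and $\ell$ may be as large as one likes.

The general setting is the following. Each site carries $\mathbb C^2\otimes\mathbb C^d$. The charge $n_x$, the ladder operators $S^\pm_x$ and $Z_x=2n_x-1$ act on the first factor. The second factor is an optional uncharged spin, absent if $d=1$. We write $\mathcal A$ for the algebra of local operators commuting with the total charge, and $\mathcal A_I$ for those supported in an interval $I$. Let $\tau$ be the shift by $\ell$ sites, and $f_k=\tau^kf$.

The Hamiltonian is a $\tau$-invariant sum of Hermitian elements of $\mathcal A$. The set $\mathcal V$ is a $\tau$-invariant family of local unitaries commuting with every $n_x$, with periodic rates $\gamma_v>0$. Both have finitely many terms per period. Observables evolve by
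$$Lf=\operatorname{ad}f+\sum_v\gamma_v(v^*fv-f),\qquad \operatorname{ad}f=i[H,f].$$
Our only further assumption is of Hörmander type.

**(B)** *The smallest unital $*$-algebra containing $\mathcal V$ and stable under $\operatorname{ad}$ is $\mathcal A$.*

Cell $k$ consists of the sites $k\ell+1,\dots,(k+1)\ell$, and $q_k$ is the average of $n_x$ over it. The current is the local operator $j=\ell^{-1}\operatorname{ad}\sum_{x>\ell}n_x$, so that $Lq_k=j_{k-1}-j_k$. Let $\omega_\rho$ be the product state that is diagonal in the charges, has density $\rho$, and is maximally mixed on the uncharged spins. Put $\chi=\rho(1-\rho)/\ell$.

The first two results concern a ring of $M$ cells.

**Theorem 1.1.** *Assume (B). There is a continuous function $D$ on $(0,1)$, bounded above and below by positive constants, with the following properties.*

*(a) For each integer $n\neq0$ and each $t\ge0$, the mode $\hat q=M^{-1/2}\sum_ke^{2\pi ink/M}q_k$ satisfies*
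$$\lim_{M\to\infty}\omega_\rho(\hat q^*e^{M^2tL}\hat q)=\chi\,e^{-4\pi^2n^2D(\rho)t}.$$

*(b) With $C_\rho(t)=\lim_M\sum_k\omega_\rho(j\,e^{tL}j_k)$, one has*
$$\chi D(\rho)=\lim_{\delta\downarrow0}\int_0^\infty e^{-\delta t}C_\rho(t)\,dt.$$

Set $\Phi(\rho)=\int_0^\rho D$. We say that states $\sigma^M$ *have profile* $\rho_0:\mathbb T\to[0,1]$ if, for all continuous $\varphi$,
$$\operatorname{tr}\sigma^M\Big|\frac1M\sum_k\varphi(k/M)q_k-\int\varphi\rho_0\Big|\longrightarrow0.$$

**Theorem 1.2.** *Assume (B). If $\sigma^M$ have profile $\rho_0$, then for each $t\geq0$ the states $e^{M^2tL^*}\sigma^M$ have profile $\rho(t,\cdot)$. Here $\rho$ is the unique $[0,1]$-valued weak solution of*
$$\partial_t\rho=\partial_y^2\Phi(\rho),\qquad\rho(0,\cdot)=\rho_0.$$

For the third result we keep the terms of (1.1) supported in $\{1,\dots,M\ell\}$ and add $(R_-\sigma-\sigma)+(R_+\sigma-\sigma)$. The map $R_-$ resets the first site to the one-site state $\omega_{\rho_-}$, and $R_+$ resets the last site to $\omega_{\rho_+}$. We need the boundary form of (B).

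**(B′)** *Condition (B) also holds on each of the half-lines $\{x\ge1\}$ and $\{x\le0\}$, for the truncated $H$ and $\mathcal V$, once the elements of $\mathcal A$ supported at the end site are added to the generators.*

**Theorem 1.3.** *Assume (B) and (B′), and let $\rho_\pm\in(0,1)$. For large $M$ the open chain has a unique stationary state. Its charge current $\mathcal J_M$ satisfies*
$$\lim_{M\to\infty}M\mathcal J_M/\ell=\Phi(\rho_-)-\Phi(\rho_+).$$

**Corollary 1.4.** *Theorems 1.1–1.3 hold for the example (1.2), for all $\Delta\in\mathbb R$, $\gamma>0$ and $\ell\ge2$. The diffusion constant in lattice units, $\ell^2D$, satisfies*
$$c\,\frac{\Delta^2(2\rho-1)^2}{1+\Delta^2}\,\frac\ell\gamma\le\ell^2D(\rho)\le\frac\ell\gamma,$$
*where $c>0$ is an absolute constant.*

Deriving diffusion from an interacting quantum dynamics is a long-standing problem (see the introduction of [1]). Dephasing of all sites is expected to produce diffusion [13]. This is supported by numerics for the XXZ chain [24], by the solution of the XX chain [25], and by theorems for one particle [9]. Han and Hartnoll [7] proved an upper bound on the diffusivity of noisy spin systems. Ampelogiannis and Doyon [1] proved a lower bound, which is positive when the jumps themselves carry charge; ours do not.

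Noise on only part of the chain raises a further difficulty. In a disordered chain it can give subdiffusion [19]. Polynomial bounds on mixing times for repeated noise patterns appear in [17]. We know of no earlier proof of any of Theorems 1.1–1.3 for an interacting chain with noise-free sites. The obstacle is that the entropy production vanishes on all observables of the long Hamiltonian segments, and no fixed number of commutators recovers them for all $\ell$.

We use modified Fisher informations with a cross term, as in Hérau [8] and Villani [22] (see [4] for difference operators). Letizia and Olla [14] used entropic hypocoercivity to obtain a hydrodynamic limit for a classical chain with noise on every particle. An $L^2$ hypocoercive method for Lindbladians is developed in [5]. The decomposition of the current follows the non-gradient method of Varadhan [21] and Quastel [18]; see also [6, 10], and [11] for stationary states. The $H^{-1}$ comparison goes back to Chang and Yau [3].

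The main new points are two. The skew information gives a hypocoercive estimate of any order, uniformly in the volume. Condition (B) gives a Liouville theorem that replaces the coercivity of the noise in the non-gradient method.

Section 2 sets up the framework and checks (B) on examples. Section 3 contains the hypocoercive estimate. Section 4 treats equilibrium, Section 5 the ring out of equilibrium, and Section 6 the open chain. Section 7 collects remarks.

## 2. The functional framework

Constants $C$ depend only on $H$, $\mathcal V$ and the rates, unless a subscript indicates otherwise. They never depend on $M$ or $\rho$.

### 2.1. A reference Dirichlet form

The state $\omega_\rho$ is a trace on $\mathcal A$. We put $\langle f,g\rangle_\rho=\omega_\rho(f^*g)$, and for $0<\rho<1$ we denote the completion by $L^2_\rho$. The adjoint of $L$ for this product is $L^*$. Below, $\|\cdot\|$ is either $\|\cdot\|_\rho$ or the Hilbert–Schmidt norm. In both cases, multiplication by $a\in\mathcal A$ on either side has norm at most $\|a\|_\infty$.

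Let $\mathcal G$ be the set of *elementary unitaries*: the $Z_x$, the clock and shift matrices of each $\mathbb C^d$, and the swaps of neighbouring sites. Those supported in an interval $I$ form a set $\mathcal G_I$. They generate a finite group whose linear span is $\mathcal A_I$. Let $\Pi_If$ be the average of $UfU^*$ over this group. Then $\Pi_I$ is the orthogonal projection onto the commutant of $\mathcal A_I$. We set
$$\mathcal E(\psi)=\sum_{a\in\mathcal G}\|[a,\psi]\|^2,\qquad\mathcal A_0=\{r\in\mathcal A:\Pi_Ir=0\text{ for some }I\}.$$
The space $\mathcal A_0$ is spanned by the $afa^*-f$ with $a\in\mathcal G$. It contains $L\mathcal A$ and all commutators of elements of $\mathcal A$.

Fix an interval $B$ containing cells $0$ and $1$ and the supports of one period of $H$ and $\mathcal V$, and large enough that $j\in\mathcal A_B$ and $\Pi_Bj=0$. Write $\Pi=\Pi_B$ and $\Pi_k=\Pi_{B+k\ell}$.

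**Lemma 2.1.** *There is a constant $C_I$, depending only on $|I|$, such that:*

- *$\|(1-\Pi_I)\psi\|^2\le C_I\sum_{a\in\mathcal G_I}\|[a,\psi]\|^2$;*
- *if $\Pi_Ir=0$, then $r$ is a sum of at most $C_I$ terms $r'$, each annihilated by some $\Pi_k$ and satisfying $\|r'\|_\rho\le2\|r\|_\rho$ for all $\rho$.*

*Proof.* Write each $U$ in the group as a word in $\mathcal G_I$. Then $f-UfU^*$ telescopes into terms $f'-af'a^*$, with $f'$ conjugate to $f$, and $\|[U,\psi]\|$ is at most the sum of the $\|[a,\psi]\|$ over the letters. Average over $U$. ∎

**Lemma 2.2.** *Let $\sigma$ be a density matrix and $\psi'=(1-\Pi_k)\sqrt\sigma$. If $Y$ is Hermitian and $\Pi_kY=0$, then*
$$|\operatorname{tr}\sigma Y|\le2\|\psi'\|(\operatorname{tr}\sigma Y^2)^{1/2}+\|Y\|_\infty\|\psi'\|^2.$$

*Proof.* We have $\sigma=\psi'\sqrt\sigma+\sqrt\sigma\psi'-\psi'^2+(\Pi_k\sqrt\sigma)^2$. The last term is fixed by $\Pi_k$, hence orthogonal to $Y$. Apply Cauchy–Schwarz to the others. ∎

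**Lemma 2.3.** *A state on $\mathcal A$, or on its half-line version, that is invariant under conjugation by the elementary unitaries is a mixture of the $\omega_\rho$. Moreover, for $a\in\mathcal G$,*
$$|\operatorname{tr}\sigma(afa^*-f)|\le2\|f\|_\infty\|[a,\sqrt\sigma]\|.$$

*Proof.* By on-site invariance, the state is determined by the joint law of the $n_x$. This law is exchangeable, so de Finetti's theorem applies. The inequality follows from $\|\sigma-\sigma'\|_1\le2\|\sqrt\sigma-\sqrt{\sigma'}\|$. ∎

### 2.2. Examples

**Lemma 2.4.** *Let $d=1$ and $H=\sum_x(t_xS_x^+S_{x+1}^-+\mathrm{h.c.})+V$. Suppose that the $t_x$ are periodic and nonzero, and that $V$ is any periodic finite-range interaction depending only on the $n_x$. If $\mathcal V$ contains $Z_x$ for $x\equiv0,1\bmod\ell$, then (B) and (B′) hold.*

*Proof.* We use a propagation argument like the one in [2]. Suppose that $n_{x-1}$ and $n_x$ belong to the generated algebra. The average of $\operatorname{ad}n_x$ and its conjugate by $Z_{x-1}$ contains only the bond $(x,x+1)$. Multiplying it on the left by $n_x$ gives a nonzero multiple of $b=S_x^+S^-_{x+1}$. Then
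$$n_{x+1}=n_x-bb^*+b^*b.$$
By induction we obtain all $n_x$ and all hopping operators, hence all swaps. On a half-line the induction starts at the end site. ∎

The same argument gives (B) in two other situations.

- *Strips.* Take a strip of any width, numbered column by column, with nonzero nearest-neighbour hopping and dephasing on one edge only. Each row determines the next.
- *Coloured noise.* Take $d=2$, let $\mathcal V$ consist of the Pauli matrices $X'_x,Z'_x$ of the uncharged spins, and add $\sum_{x\equiv0,1}Z'_xn_x$ to $H$. Then $\operatorname{ad}X'_x$ yields $n_x$ for $x\equiv0,1$. Here no noise acts directly on the charges, which see a sparse telegraph field.

## 3. The hypocoercive estimate

We work on the ring and treat two cases together:

1. $\psi=u_t=e^{tL^*}u_0$, with $u_0$ commuting with the total charge, and the norm $\|\cdot\|_\rho$;
2. $\psi=\sqrt{\sigma_t}$, with $\sigma_t$ a faithful solution of (1.1), and the Hilbert–Schmidt norm.

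For Hermitian $b$, put $\mathcal I_b=\|[b,\psi]\|^2$. In case 1 this is a convex function of $u$. In case 2 it is twice the skew information, which is convex in $\sigma$ by the theorem of Wigner and Yanase [23] (see also [15]).

Let $A_0$ be the family of real and imaginary parts of the $v\in\mathcal V$, and let $A_i=\operatorname{ad}^iA_0$. Set
$$P_i=\sum_{a\in A_i}\mathcal I_a,\qquad\bar P_i=P_0+\dots+P_i.$$
Suppose that $b$ is a polynomial in elements of $A_0,\dots,A_i$. The Leibniz rule $[ab,\psi]=a[b,\psi]+[a,\psi]b$ gives
$$\sum_k\|[b_k,\psi]\|^2\le C_b\bar P_i.\tag{3.1}$$
There are finitely many elementary unitaries per period. Hence (B) provides $r\ge1$ such that
$$\mathcal E\le C\bar P_r,\qquad\bar P_{r+1}\le C\mathcal E.\tag{3.2}$$
For $0<\varepsilon\le1$ and $i<r$, we introduce the modified information
$$G_i=\sum_{a\in A_i}\mathcal I_{a-\varepsilon\operatorname{ad}a}.$$

**Lemma 3.1.** *One has* $\dfrac{d}{dt}G_i\le-\varepsilon P_{i+1}+C\varepsilon^{-1}\bar P_i+C\varepsilon^2\bar P_{i+2}$.

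*Proof.* Write $a'=\operatorname{ad}a$, $a''=\operatorname{ad}a'$ and $b=a-\varepsilon a'$. The Hamiltonian flow acts on $\psi$ by conjugation. By Young's inequality, its contribution to $\frac d{dt}\mathcal I_b$ is
$$2\operatorname{Re}\langle[a-\varepsilon a',\psi],[a'-\varepsilon a'',\psi]\rangle\le-\varepsilon\mathcal I_{a'}+2\varepsilon^{-1}\mathcal I_a+2\varepsilon^2(\mathcal I_{a'}+\mathcal I_{a''}).$$
By convexity, the contribution of $v$ is at most $\gamma_v(\mathcal I_{v^*bv}-\mathcal I_b)$. This vanishes unless the supports of $v$ and $b$ meet, which happens for boundedly many $v$. For those,
$$\mathcal I_{v^*bv}\le2\mathcal I_{v^*av}+2\varepsilon^2\mathcal I_{v^*a'v}.$$
By (3.1), the sum of these terms over $a$ and $v$ is at most $C(\bar P_i+\varepsilon^2\bar P_{i+1})$. ∎

**Proposition 3.2.** *For every solution of (1.1),*
$$\int_0^\infty\mathcal E(\sqrt{\sigma_t})\,dt\le CM.\tag{3.3}$$
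*In case 1,*
$$\int_0^t\mathcal E(u_s)\,ds\le C\big(\|u_0\|_\rho^2-\|u_t\|_\rho^2+\mathcal E(u_0)\big).\tag{3.4}$$

*Proof.* Let $I_i=\mathcal E(\psi_0)+\int_0^t\bar P_i$. Since $G_i\ge0$ and $G_i(0)\le C\mathcal E(\psi_0)$, integration of Lemma 3.1 gives
$$I_{i+1}\le C\varepsilon^{-2}I_i+C\varepsilon I_{i+2}.$$
If $I_{i+2}\le CI_{i+1}$, a small choice of $\varepsilon$ yields $I_{i+1}\le CI_i$. By (3.2) this downward induction starts at $i=r-1$. Therefore
$$\int_0^t\mathcal E\le C\Big(\mathcal E(\psi_0)+\int_0^tP_0\Big).$$

In case 1, $\frac d{dt}\|u\|_\rho^2=-\sum_v\gamma_v\|[v,u]\|_\rho^2\le-P_0/C$. This proves (3.4).

In case 2, the relative entropy satisfies $\operatorname{Ent}(\sigma'|\sigma)\ge\|\sqrt{\sigma'}-\sqrt\sigma\|^2$. Hence
$$\frac d{dt}\operatorname{tr}\sigma\log\sigma=-\sum_v\gamma_v\operatorname{Ent}(v\sigma v^*|\sigma)\le-P_0/C.$$
The entropy and $\mathcal E(\psi_0)$ are both $O(M)$, which proves (3.3) for faithful states. The general case follows by continuity. ∎

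## 4. The chain at equilibrium

### 4.1. Decomposition of the current at fixed density

Write $r\equiv r'$ if $r-r'\in(1-\tau)\mathcal A_0$. By Lemma 2.1,
$$[r]_\rho=\inf\{\|z\|_\rho:\ z\in\mathcal A,\ \Pi z=0,\ z\equiv r\}$$
is a finite seminorm on $\mathcal A_0$.

**Proposition 4.1.** *For $0<\rho<1$, the space $L\mathcal A+\mathbb C(q_0-q_1)$ is dense in $\mathcal A_0$ for $[\,\cdot\,]_\rho$.*

*Proof.* Let $\Lambda$ be a linear form on $\mathcal A_0$, bounded by $[\,\cdot\,]_\rho$ and vanishing on that space. By Hahn–Banach, it suffices to show that $\Lambda=0$.

The form $\Lambda$ is $\tau$-invariant. There is $F\in L^2_\rho$ with $\Pi F=0$ such that $\Lambda(z)=\langle F,z\rangle_\rho$ whenever $\Pi z=0$. For $f\in\mathcal A$, the form $\Lambda_f=\sum_k\langle f_k,\cdot\rangle_\rho$ is represented in the same way by the finite sum $F^f=\sum_k(1-\Pi)f_k$.

*Step 1: $F$ is a limit of elements $F^f$.* Take as *letters* the normalized products of one of $1,\ n-\rho,\ S^+,\ S^-$ with a Weyl matrix of $\mathbb C^d$. Finite tensor products $e$ of letters with total charge zero form an orthonormal basis of $L^2_\rho$. The *degree* of $e$ is its number of letters other than $1$. Call $e$ *classical* if it involves only $1$ and $n-\rho$.

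For $a\in\mathcal G$ we have $aea^*=\zeta e^a$, where $|\zeta|=1$ and $e^a$ is a basis element of the same degree. If $e$ is not classical, some on-site $a$ has $e^a=e$ and $\zeta\ne1$. In that case $e\in\mathcal A_0$, and we put $c(e)=\Lambda(e)$. If $e$ is classical of degree $n$, we put $c(e)=\Lambda(e-e^{(n)})$, for a fixed classical $e^{(n)}$ of degree $n$. Then
$$\mathcal D(c):=\sum_{a\in\mathcal G_B}\sum_e|\zeta c(e^a)-c(e)|^2=\sum_{a\in\mathcal G_B}\|[a,F]\|_\rho^2.$$
By Lemma 2.1, this is comparable to $\|F\|_\rho^2$. Every elementary unitary has a translate in $\mathcal G_B$.

We claim that $c$ is $\tau$-invariant. This is clear on non-classical elements. On classical elements of degree $n$, the difference $c(\tau e)-c(e)$ is a constant $\kappa_n$.

- For $n=1$, $\kappa_1=0$ because $\Lambda(q_0-q_1)=0$.
- For $n\ge2$, one passes from $e$ to $\tau e$ by $n\ell$ swaps. As the diameter of $e$ grows, these swaps contribute a vanishing tail of the convergent sum $\mathcal D(c)$. Hence $\kappa_n=0$.

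Thus $c$ is a function on translation classes, and finitely supported functions correspond to the $\Lambda_f$. We must approximate $c$ by such functions in $\mathcal D$. The form $\mathcal D$ splits according to degree and to classical or non-classical type, so we may treat one piece at a time.

On the non-classical piece of degree $n$, the on-site terms show that $c$ is square summable over classes. There $\mathcal D$ is at most $Cn$ times the squared $\ell^2$ norm, so truncation works. The classical piece of degree $1$ has finitely many classes.

For classical elements of degree $n\ge2$, a class is specified by its first position modulo $\ell$ and its $n-1$ gaps. A unit change of one of these coordinates takes at most $n$ swaps. Let $U_R$ be the set of classes with all gaps at most $2R$, and let $c_R$ be the mean of $c$ on $U_R$. The Poincaré inequality on a box gives
$$\sum_{U_R}|c-c_R|^2\le C_nR^2\mathcal D(c).$$
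Put $\theta_R=\min\{1,(2-\text{largest gap}/R)_+\}$. A swap changes $\theta_R$ by at most $1/R$. Hence the finitely supported functions $\theta_R(c-c_R)$ are bounded in $\mathcal D$. Their differences converge pointwise to those of $c$, so they converge weakly. Closed subspaces are weakly closed, and Step 1 follows.

*Step 2: $F$ commutes with the noise.* Let $L_0$ be the part of $L$ formed by the period of terms contained in $B$. It is bounded on $L^2_\rho$, and $\Pi L_0=L_0\Pi=0$. Translation invariance gives
$$0=\Lambda(Lf)=\langle F,L_0F^f\rangle_\rho.$$
Let $F^f\to F$ and take real parts. We obtain $\sum\gamma_v\|[v,F]\|_\rho^2=0$, the sum running over that period. Therefore
$$\Lambda([v,f])=0\qquad\text{for all }v\in\mathcal V,\ f\in\mathcal A.$$
Since $\Lambda\circ L=0$, it follows that $\Lambda\circ\operatorname{ad}=0$.

*Step 3: the commutator condition.* Let
$$\mathcal B=\{a\in\mathcal A:\Lambda([a,f])=0\text{ for all }f\in\mathcal A\}.$$
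This is a unital algebra, because $[ab,f]=[a,bf]+[b,fa]$. It contains each $v$, hence also $v^*$, which is a polynomial in $v$. It is stable under $\operatorname{ad}$, because
$$[\operatorname{ad}a,f]=\operatorname{ad}[a,f]-[a,\operatorname{ad}f].$$
By (B), $\mathcal B=\mathcal A$. Commutators span $\mathcal A_0$, so $\Lambda=0$. ∎

### 4.2. The diffusion coefficient and proof of Theorem 1.1

Call a pair $(D',z)$ *admissible* if $D'\in\mathbb R$, $z=z^*\in\mathcal A$, $\Pi z=0$, and
$$j=Lf+D'(q_0-q_1)+g-\tau g+z\qquad\text{for some }f\in\mathcal A,\ g\in\mathcal A_0.\tag{4.1}$$
This notion does not involve $\rho$. The pair $(0,j)$ is admissible. Since $j$ annihilates the vectors in which $B$ is empty or full, $\|j\|_\rho^2\le C\chi$. By Proposition 4.1, after taking Hermitian parts, each $\rho\in(0,1)$ has admissible pairs with $\|z\|_\rho$ arbitrarily small.

Put $p=2\pi n/M$, $\lambda=|e^{ip}-1|^2$ and $\hat f=M^{-1/2}\sum_ke^{ipk}f_k$. Define
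$$u_t=e^{tL^*}\hat q,\qquad\Gamma(t)=\chi^{-1}\langle u_t,\hat q\rangle_\rho,\qquad\alpha=1-\operatorname{Re}\Gamma.$$
We have $\chi|\Gamma|^2\le\|u_t\|_\rho^2\le\chi$ and $\mathcal E(\hat q)\le C\chi\lambda$. With (3.4), this gives
$$\|u_t-\hat q\|_\rho^2\le2\chi\alpha(t),\qquad\int_0^t\mathcal E(u_s)\,ds\le C\chi(\alpha(t)+\lambda).\tag{4.2}$$
Lemma 2.1 and Cauchy–Schwarz give
$$|\langle u,\hat z\rangle_\rho|\le C\|z\|_\rho\,\mathcal E(u)^{1/2},\qquad|\langle u,\hat g\rangle_\rho|\le C_g\,\mathcal E(u)^{1/2}.\tag{4.3}$$
The conservation law reads $\chi\Gamma'=(e^{ip}-1)\langle u_t,\hat\jmath\rangle_\rho$. Insert (4.1), use $\langle u_t,L\hat f\rangle_\rho=\frac d{dt}\langle u_t,\hat f\rangle_\rho$, and integrate. We get
$$\Big|\Gamma(t)-1+D'\lambda\int_0^t\Gamma\Big|\le C_{f,\rho}\sqrt{\lambda\alpha}+\Big(C\frac{\|z\|_\rho}{\sqrt\chi}+C_{g,\rho}\sqrt\lambda\Big)\sqrt{\lambda t(\alpha+\lambda)}.\tag{4.4}$$

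*Definition and continuity of $D$.* Put $\tilde\Gamma(s)=\Gamma(s/\lambda)$. As $M\to\infty$, locally uniformly in $s$,
$$\Big|\tilde\Gamma(s)-1+D'\int_0^s\tilde\Gamma\Big|\le C\chi^{-1/2}\|z\|_\rho\sqrt s+o(1).\tag{4.5}$$
The pair $(0,j)$ shows that $\operatorname{Re}\tilde\Gamma\ge1/2$ on $[0,s_0]$ for large $M$, with $s_0$ independent of $\rho$. Subtracting (4.5) for two admissible pairs at $s=s_0$ gives
$$|D'-D''|\le C\chi^{-1/2}(\|z'\|_\rho+\|z''\|_\rho).$$
Hence $D'$ has a limit $D(\rho)$ as $\|z\|_\rho\to0$, and every admissible pair satisfies
$$|D(\rho)-D'|\le C\chi^{-1/2}\|z\|_\rho.\tag{4.6}$$
The pair $(0,j)$ now gives $|D|\le C$. Since $\|z\|_\rho$ is continuous in $\rho$, (4.6) also shows that $D$ is continuous. Gronwall's lemma applied to (4.5) yields $\tilde\Gamma(s)\to e^{-Ds}$, which is (a).

*Positivity.* Apply (4.3) to $z=q_0-q_1$. This gives $\lambda\chi|\Gamma|^2\le C\mathcal E(u_t)$. By (4.2), $\int_0^\infty|\tilde\Gamma|^2ds\le C$. Fatou's lemma then gives $\int_0^\infty e^{-2Ds}ds\le C$, so $D\ge1/(2C)$.

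*The Green–Kubo formula.* We have $\Gamma'(0)=0$ and $L^*\hat q=-L\hat q$. Hence $\chi\Gamma''=-\lambda\langle\hat\jmath,e^{tL}\hat\jmath\rangle_\rho$.

By the Lieb–Robinson bound for Lindblad dynamics [16], $e^{tL}j$ has an infinite-volume limit and exponentially small tails, uniformly in $M$ and for bounded $t$. So $C_\rho$ exists, and at fixed $t$,
$$\frac{\alpha(t)}\lambda\longrightarrow\Sigma(t):=\chi^{-1}\int_0^t(t-s)C_\rho(s)\,ds.$$
Dividing (4.4) by $\lambda$ and letting $M\to\infty$, we obtain
$$|\Sigma(t)-D't|\le C_{f,\rho}\sqrt{\Sigma(t)}+C\chi^{-1/2}\|z\|_\rho\sqrt{t(\Sigma(t)+1)}.$$
The pair $(0,j)$ shows that $\Sigma(t)=O(t)$ as $t\to\infty$. Pairs with small $\|z\|_\rho$ then show that $\Sigma(t)/t\to D$. Finally,
$$\chi^{-1}\int_0^\infty e^{-\delta t}C_\rho\,dt=\delta^2\int_0^\infty e^{-\delta t}\Sigma\,dt\longrightarrow D.$$
This proves (b). ∎

### 4.3. A decomposition uniform in the density

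From now on, $f^K_k$ denotes the average of $f_{k-K},\dots,f_{k+K}$, and $f^K=f^K_0$.

**Proposition 4.2.** *For each $\varepsilon>0$ there are Hermitian $f,g,z\in\mathcal A$ such that*
$$j=Lf+g-\tau g+z,\qquad\Pi z=0,$$
*and, for all $\rho\in[0,1]$,*
$$\|z\|_\rho\le\varepsilon,\qquad|\omega_\rho(g)-\Phi(\rho)|\le\varepsilon.$$

*Proof.* Each point of $[0,1]$ has a neighbourhood on which some admissible pair satisfies $\|z\|_\rho<\varepsilon$. At the endpoints we use $(0,j)$. Choose a finite smooth partition of unity $(\theta_i)$ subordinate to these neighbourhoods. Let $f^{(i)},D^{(i)},g^{(i)},z^{(i)}$ be the corresponding terms in (4.1). Put
$$\tilde D=\sum_i\theta_iD^{(i)},\qquad\tilde\Phi(\rho)=\int_0^\rho\tilde D.$$
Since $\chi^{-1/2}$ is integrable, (4.6) gives $|\tilde\Phi-\Phi|\le C\varepsilon$.

Multiply the $i$-th identity by $\theta=\theta_i(q^K)$ and sum over $i$. For large $K$, $\theta$ commutes with $\mathcal A_B$ and with all the local terms of the identity. Write $r\approx r'$ if $r-r'\equiv z'$ for some $z'$ with $\Pi z'=0$ and $\sup_\rho\|z'\|_\rho\to0$ as $K\to\infty$. We treat the four terms in turn, dropping the index $i$.

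*The term $Lf$.* We have $L(\theta f)-\theta Lf=i[H,\theta]f$. Only boundedly many terms $h$ of $H$ contribute, namely those crossing an end of the block. Each gives a commutator $i[h,\theta f]$ of norm $O(1/K)$. By Lemma 2.1, $\theta Lf\approx L(\theta f)$.

*The term $g-\tau g$.* We have
$$\theta(g-\tau g)=(1-\tau)(\theta g)+(\tau\theta-\theta)\tau g.$$
Here $\theta g\in\mathcal A_0$. The last term is $O(1/K)$ and is annihilated by $\Pi_I$ for a fixed $I$. Hence $\theta(g-\tau g)\approx0$.

*The term $z$.* The operator $\sum_i\theta_i(q^K)z^{(i)}$ is annihilated by $\Pi$. By the law of large numbers, its $\rho$-norm is at most $\varepsilon+o(1)$, uniformly in $\rho$.

*The gradient term.* We claim that
$$\tilde D(q^K)(q_0-q_1)\approx(1-\tau)\tilde\Phi(q^K).$$
Let $s$ be the average of $q_{-K},\dots,q_{K+1}$. Let $\Psi_k$ be $\tilde\Phi$ evaluated at the average of these variables with $q_k$ omitted. Then
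$$(1-\tau)\tilde\Phi(q^K)=\sum_{k=-K}^K(\Psi_{k+1}-\Psi_k),\qquad\Psi_{k+1}-\Psi_k=\frac{\tilde D(s)(q_k-q_{k+1})}{2K+1}+O(K^{-2}).$$
The $k$-th term is odd under the exchange of cells $k$ and $k+1$, so $\Pi_k$ annihilates it. Translating it by $-k$ and summing, we find that $(1-\tau)\tilde\Phi(q^K)$ is equivalent under $\equiv$ to an element of $\ker\Pi$ of the form
$$(q_0-q_1)\frac1{2K+1}\sum_{k=-K}^K\tilde D(\tau^{-k}s)+O(1/K).$$
The claim follows from the law of large numbers.

Altogether we obtain the required identity, with $g\in\tilde\Phi(q^K)+\mathcal A_0$ and $\sup_\rho\|z\|_\rho\le\varepsilon+o(1)$. The state $\omega_\rho$ vanishes on $\mathcal A_0$, so $\omega_\rho(g)\to\tilde\Phi(\rho)$ uniformly. It remains to take $K$ large, take Hermitian parts, and rename $\varepsilon$. ∎

### 4.4. The XXZ chain and proof of Corollary 1.4

Lemma 2.4 gives (B) and (B′), so only the two bounds remain. Put $\iota_x=i(S_x^+S_{x+1}^--S_x^-S_{x+1}^+)$. Then $j=\iota_\ell/\ell$ and $\|\iota_x\|_\rho^2=2\rho(1-\rho)$. Let
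$$J=M^{-1/2}\sum_kj_k,\qquad u=(\delta-L)^{-1}J,\qquad\mathcal S(f)=\frac\gamma2\sum_v\|vfv-f\|_\rho^2.$$
Then $\langle J,u\rangle_\rho=\delta\|u\|_\rho^2+\mathcal S(u)$. By Theorem 1.1(b), this tends to $\chi D$ as $M\to\infty$ and then $\delta\to0$.

For the upper bound, note that $j_k$ changes sign under conjugation by the noise operator $Z_{(k+1)\ell}$. Therefore
$$\langle J,u\rangle_\rho\le\tfrac12\|j\|_\rho\,(2\mathcal S(u)/\gamma)^{1/2}.$$
It follows that $\chi D\le\|j\|_\rho^2/(2\gamma)$, that is, $\ell^2D\le\ell/\gamma$.

For the lower bound, we use the total energy current $\Theta=M^{-1/2}\sum_xi[h_{x-1},h_x]$, which commutes with $H$ [26]. The equation for $u$ and Cauchy–Schwarz give
$$\langle\Theta,J\rangle_\rho^2\le\big(\delta\|\Theta\|_\rho^2+\mathcal S(\Theta)\big)\langle J,u\rangle_\rho.$$
The operator $i[h_{x-1},h_x]$ is the sum of a hopping term between $x-1$ and $x+1$ and of
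$$\Delta(n_{x+1}-\tfrac12)\iota_{x-1}+\Delta(n_{x-1}-\tfrac12)\iota_x.$$
Hence $\langle\Theta,J\rangle_\rho=2\Delta(2\rho-1)\chi$, and $\|\Theta\|_\rho$ is bounded in $M$. Each cell has only two noisy sites, so $\mathcal S(\Theta)\le c'\gamma(1+\Delta^2)\rho(1-\rho)$ with an absolute constant $c'$. Letting $M\to\infty$ and $\delta\to0$ gives the lower bound. ∎

## 5. The ring out of equilibrium and proof of Theorem 1.2

### 5.1. The discrete diffusion equation

Let $m_k(t)\in[0,1]$ solve
$$\dot m_k=\Phi(m_{k+1})-2\Phi(m_k)+\Phi(m_{k-1}),\qquad m_k(0)=M\int_{k/M}^{(k+1)/M}\rho_0.$$
The function $\Phi$ is increasing and bi-Lipschitz. Differentiating $\sum m_k^2$ therefore gives
$$\int_0^\infty\sum_k(\Phi(m_{k+1})-\Phi(m_k))^2\,dt\le CM.\tag{5.1}$$
The step functions $m_{\lfloor My\rfloor}(M^2t)$ are weakly equicontinuous in $t$. By (5.1), they are precompact in $L^2_{\rm loc}$ of space-time, and their limits are weak solutions.

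The weak solution is unique: by monotonicity of $\Phi$, the $H^{-1}$ distance between two solutions cannot increase. So the step functions converge weakly to $\rho(t,\cdot)$ for every $t$, and it suffices to compare $q_k$ with $m_k$.

### 5.2. The comparison

Fix $T>0$. Write $\operatorname{Av}$ for the expectation in $\sigma_t$, averaged over $k$ and over $t\in[0,M^2T]$. By (3.3) and Lemma 2.3, each limit point of the state $f\mapsto\operatorname{Av}f_k$ is a mixture of the $\omega_\rho$. Thus, for Hermitian $f\in\mathcal A$,
$$\limsup_M\operatorname{Av}f_k\le\sup_\rho\omega_\rho(f).\tag{5.2}$$

Fix an integer $R$. Put $\xi_k=q_k^R-m_k$, and let a bar denote the average over $k$. Define $w_k$ and $W$ by
$$w_k-w_{k-1}=\bar\xi-\xi_k,\qquad\bar w=0,\qquad W=M^{-3}\sum_kw_k^2.$$
Each $w_k$ is an affine function of the $q_i$, and $\|w_k\|_\infty\le2M$. Its coefficients change by at most $1/R$ from one cell to the next when $M>2R$.

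The distribution of $\bar\xi$ is conserved, and the hypothesis gives $\bar\xi\to0$ in probability. The hypothesis also gives $\operatorname{tr}\sigma^MW(0)\to0$. Indeed, $w_k/M$ tests $q-m$ against a function that is bounded and of bounded variation, uniformly in $k$, and such functions form a precompact set in $L^1$.

Let $J_k=j_k^R+\Phi(m_{k+1})-\Phi(m_k)$. Then $(\partial_t+L)w_k=J_k-\bar J$. Since $w_k$ commutes with the noise, $L$ obeys the Leibniz rule on products with $w_k$. With $a\circ b=(ab+ba)/2$, we get
$$\Big[\operatorname{tr}\sigma_tW\Big]_0^{M^2T}=2T\operatorname{Av}\Big(w_k^R\circ j_k+w_k\big(\Phi(m_{k+1})-\Phi(m_k)\big)\Big).\tag{5.3}$$
We insert Proposition 4.2 and estimate the three resulting terms as $M\to\infty$.

*The term $z$.* Let $I$ be an interval containing $B$ and the support of $z$. On $I+k\ell$, replace the coefficients of the $n_x$ in $w^R_k$ by a common value. This changes $w_k^R$ by $O(1/R)$ in norm, and the resulting operator $\tilde w_k$ commutes with $\mathcal A_{I+k\ell}$. Then $Y=\tilde w_kz_k$ is Hermitian, $\Pi_kY=0$, and $Y^2\le CM^2z_k^2$. Lemmas 2.1 and 2.2, together with (3.3), give
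$$|\operatorname{Av}(w_k^R\circ z_k)|\le CT^{-1/2}(\operatorname{Av}z_k^2)^{1/2}+C_z/R+o(1).$$
By (5.2), the right side is at most $CT^{-1/2}\varepsilon+C_z/R+o(1)$.

*The term $Lf$.* We have
$$w_k^R\circ Lf_k=(\partial_t+L)(w_k^R\circ f_k)-(J_k^R-\bar J)\circ f_k.$$
The total derivative contributes $O(1/M)$. Averaging and removing the mean are contractions in $\ell^2$, so the other term contributes at most $\|f\|_\infty(\operatorname{Av}J_k^2)^{1/2}$. Since $\omega_\rho(j)=0$, we have $\omega_\rho((j^R)^2)\le C/R$. By (5.1) and (5.2), the contribution is at most $C_fR^{-1/2}+o(1)$.

*The remaining terms.* Summation by parts turns them into
$$-\operatorname{Av}\big((\xi_k-\bar\xi)\circ(g_k^R-\Phi(m_k))\big).$$
The part containing $\bar\xi$ tends to zero. The law of large numbers gives
$$\sup_\rho\|g^R-\Phi(q^R)\|_\rho\le\varepsilon+C_gR^{-1/2}.$$
By (5.2), we may therefore replace $g_k^R$ by $\Phi(q_k^R)$ at that cost. What is left is
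$$-\operatorname{Av}\big((q_k^R-m_k)(\Phi(q_k^R)-\Phi(m_k))\big)\le0.$$

We conclude from (5.3) that
$$\limsup_{R\to\infty}\ \limsup_{M\to\infty}\ \operatorname{tr}\sigma_{M^2T}W\le C_T\,\varepsilon.$$
The left side does not depend on $\varepsilon$, so it is zero. For smooth $\varphi$, summation by parts gives
$$\Big|\frac1M\sum_k\varphi(k/M)(q_k-m_k)\Big|\le C_\varphi\big(W^{1/2}+|\bar\xi|+R/M\big).$$
Theorem 1.2 follows, since smooth functions are dense in the continuous ones. ∎

## 6. The open chain and proof of Theorem 1.3

### 6.1. The stationary state

The support of a stationary state is invariant under the jump operators, which here span all operators at the end sites and include each $v$. Since the dissipative terms have the form "channel minus identity", the support is also invariant under $H$. By (B) and (B′), these operators generate the full matrix algebra. Hence every stationary state is faithful. It is then unique, since the line through two distinct ones would contain a non-faithful one. Call it $\sigma$, and put
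$$\beta=\sum_\pm\|\sqrt{R_\pm\sigma}-\sqrt\sigma\|^2.$$

**Lemma 6.1.** *One has $\mathcal E(\sqrt\sigma)+\beta\le C_{\rho_\pm}|\mathcal J_M|$.*

*Proof.* Add to $A_0$ a Hermitian basis of the elements of $\mathcal A$ at each end site, and use the Hamiltonian of the open chain in $\operatorname{ad}$. By (B) and (B′), (3.2) holds uniformly in $M$.

In Lemma 3.1, each reservoir contributes at most $\mathcal I_b(R_\pm\sigma)-\mathcal I_b(\sigma)$, by convexity. There are two cases.

- If $b$ does not act on the end site, this is nonpositive. Indeed, $\mathcal I_b(R_\pm\sigma)$ does not depend on the state to which that site is reset. The reset to the maximally mixed state is an average of conjugations that fix $b$, so convexity applies again.
- For the boundedly many other $b$, we use $\mathcal I_b(R_\pm\sigma)\le2\mathcal I_b(\sigma)+C\beta$.

Stationarity now gives
$$\varepsilon P_{i+1}\le C\varepsilon^{-1}(\bar P_i+\beta)+C\varepsilon^2\bar P_{i+2}.$$
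The induction of Proposition 3.2 yields $\mathcal E\le C(P_0+\beta)$. The new elements of $A_0$ commute with $\sqrt{R_\pm\sigma}$ at their respective ends, so they contribute at most $C\beta$ to $P_0$.

Finally, put $\mu_\pm=\log(\rho_\pm/(1-\rho_\pm))$. Pair the stationary equation with $\log\sigma$. Since $R_\pm\sigma$ is a product across the end site, we obtain
$$\sum_v\gamma_v\operatorname{Ent}(v\sigma v^*|\sigma)+\sum_\pm\big(\operatorname{Ent}(R_\pm\sigma|\sigma)+\operatorname{Ent}(\sigma|R_\pm\sigma)\big)=(\mu_--\mu_+)\mathcal J_M.$$
The left side is at least $(P_0+\beta)/C$. ∎

### 6.2. The current

Constants may now depend on $\rho_\pm$. Away from the ends, $\operatorname{tr}\sigma j_k=\mathcal J_M/\ell$. Summing Lemma 2.2 over $k$ with $Y=j_k$ gives
$$M|\mathcal J_M|\le C(M\mathcal E)^{1/2}+C\mathcal E.$$
By Lemma 6.1 and the bound $|\mathcal J_M|\le1$, it follows that
$$|\mathcal J_M|+\mathcal E(\sqrt\sigma)+\beta\le C/M.\tag{6.1}$$

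Take $f,g,z$ from Proposition 4.2. Sum the identity for $j_k$ over $k_0\le k<M-k_0$, where $k_0$ is fixed and large enough that all supports stay away from the ends. Stationarity removes the terms $Lf_k$, so
$$(M-2k_0)\mathcal J_M/\ell=\operatorname{tr}\sigma g_{k_0}-\operatorname{tr}\sigma g_{M-k_0}+\sum_k\operatorname{tr}\sigma z_k.$$
By Lemma 2.3 and (6.1), the spatial averages of $\sigma$ accumulate only at mixtures of the $\omega_\rho$. Lemma 2.2 and (6.1) then bound the last sum by $C\varepsilon+o(1)$.

Any limit of $\sigma$ seen from the left end is likewise a mixture $\int\omega_\rho\,\nu(d\rho)$. Since $\beta\to0$, its first site has density $\rho_-$ and is independent of the others. Thus $\int\rho\,d\nu=\rho_-$ and $\int\rho^2d\nu=\rho_-^2$, so $\nu=\delta_{\rho_-}$. The same argument applies at the right end. Consequently,
$$\limsup_M\big|M\mathcal J_M/\ell-\Phi(\rho_-)+\Phi(\rho_+)\big|\le C\varepsilon.$$
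Since $\varepsilon$ is arbitrary, Theorem 1.3 follows. ∎

## 7. Extensions and remarks

1. No smallness of the interaction or largeness of the noise is assumed. Theorem 1.2 allows arbitrary pure or entangled initial states having a profile.

2. Two dephased sites per period cannot be replaced by one in Lemma 2.4. Consider (1.2) with noise only at $x\equiv0\bmod\ell$, on a ring with $M$ even. The projection onto the one-particle state $\sin(\pi x/\ell)$ commutes with $H$ and with the noise, so (B) fails. Our theorems say nothing about that case.

3. The constants of Section 3 deteriorate with the order of the commutators. Corollary 1.4 is uniform in $\ell$, but its lower bound degenerates at $\rho=1/2$ and at $\Delta=0$. Theorem 1.1 still gives $D>0$ there for each $\ell$.

4. Noise at random positions with unbounded gaps, higher dimensions, and chains without noise are not treated here.
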